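\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[authoryear,round]{natbib}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\op}{\mathrm{op}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\Err}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\dtv}{d_{\mathrm{TV}}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\title{\Large\bfseries A three-moment theorem for multivariate nonlinear statistics\\ in convex distance}
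\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove two-sided Berry--Esseen bounds over convex sets for a sum of $n$ independent random vectors in $\R^d$ plus a general remainder. Up to an explicit error term, the convex distance to the Gaussian is comparable to the Frobenius distance between the first three moments of the statistic and those of the Gaussian. The constants do not depend on the dimension, and the error term can tend to zero while the norm of the remainder tends to infinity. For regular statistics, this gives a necessary and sufficient condition for the central limit theorem over convex sets when $d\le n^{2/3-\eps}$. The exponent $2/3$ is optimal. The lower bound rests on a new fact about Gaussian space: every cubic Hermite polynomial has correlation at least an absolute constant with some convex set. As applications, we show that bias-corrected M-estimators, including least squares and logistic regression, are Gaussian over all convex sets in this range, and that sample means and $U$-statistics are Gaussian there exactly when Mardia's skewness is $o(n)$.
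\end{abstract}

\section{Introduction}

How fast may the dimension of a statistic grow before its Gaussian approximation fails on some convex set? For random vectors $U,V$ in $\R^d$, put
\[
d_c(U,V):=\sup_{A\in\mathcal A}|\P(U\in A)-\P(V\in A)|,
\]
where $\mathcal A$ is the class of convex Borel sets, and let $Z\sim\mathcal N(0,I_d)$.

For a sum $W=\sum_{i=1}^nX_i$ of independent centered vectors with $\Var(W)=I_d$, the worst case is now understood. \citet{Bentkus} bounded $d_c(W,Z)$ by $Cd^{1/4}\sum_i\E|X_i|^3$, and \citet{FK} gave a bound in terms of fourth moments. \citet{Ling} and \citet{Zhilova} recently removed the factor $d^{1/4}$ from the first bound, and Zhilova also proved
\begin{equation}\label{eq:zhilova}
d_c(W,Z)\le C\Big(\sum_{i=1}^n\E|X_i|^4\Big)^{1/2}.
\end{equation}
If $|X_i|$ is of order $\sqrt{d/n}$, this is of order $d/\sqrt n$. Zhilova showed that the uniform law on the vertices of a simplex attains this rate.

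Now let $\xi_1,\dots,\xi_n$ be independent random elements, and consider a statistic
\begin{equation}\label{eq:setup}
T=T(\xi_1,\dots,\xi_n)=W+D,\qquad W=\sum_{i=1}^nX_i,\qquad \E X_i=0,\qquad \sum_{i=1}^n\Var(X_i)=I_d,
\end{equation}
where $X_i$ is a function of $\xi_i$. Let $\Delta_iD$ be the change in $D$ when $\xi_i$ is replaced by an independent copy. Following \citet{CS} and \citet{SZ}, \citet{CYZ} proved that
\begin{equation}\label{eq:cyz}
d_c(T,Z)\le C\big(d^{1/4}\gamma_1+(1+\log d)\gamma_2+d^{1/8}\gamma_3+\E|D|\big),
\end{equation}
with $\gamma_1^2=\sum_i\|X_i\|_4^4$, $\gamma_2=\sum_i\|X_i\|_4\|\Delta_iD\|_2$ and $\gamma_3^2=\sum_i\|X_i\|_4^2\|\Delta_iD\|_2$. Their paper is the starting point of this one.

A bound of this form needs $|D|\to0$, whatever its dimensional factors. For least squares with Gaussian data, $|D|$ is of order $d/\sqrt n$. So the linear part and the remainder each impose a barrier at $d=\sqrt n$. Moreover, \eqref{eq:zhilova} and \eqref{eq:cyz} give only sufficient conditions. Two questions remain. Can Gaussian approximation over all convex sets be proved beyond $d=\sqrt n$, where the statistic is no longer close to its linear part? And what decides whether it holds for a given statistic?

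We answer both questions for $d\le n^{2/3-\eps}$. Let
\[
\kappa:=|\E T|+|\Var(T)-I_d|+|\E(T-\E T)^{\otimes3}|,
\]
where $|\cdot|$ is the Frobenius norm. Our main results give
\begin{equation}\label{eq:intro}
c\min\{1,\kappa\}-C\Err\ \le\ d_c(T,Z)\ \le\ C(\kappa+\Err).
\end{equation}
The error term $\Err$ does not contain $\E|D|$. It involves the operator norm of the matrix $(\Delta_1D,\dots,\Delta_nD)$ and the Hoeffding components of $D$ of order three and higher. In our applications $\Err\le Cn^{\eps}d^{3/4}/\sqrt n$, so the central limit theorem holds over convex sets if and only if $\kappa\to0$. This criterion is false at $d\asymp n^{2/3}$.

Two-sided estimates are known in dimension one; see \citet{Hall} for sums and \citet{NP15} for Wiener chaos. In growing dimension, the lower bounds that we know of concern particular distributions. The price of \eqref{eq:intro} is a high moment assumption and the loss of $n^\eps$, so it does not replace \eqref{eq:zhilova} or \eqref{eq:cyz} when only four moments exist.

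The upper bound uses the Gaussian interpolation of \citet{Gotze} and an iterated discrete integration by parts. Such iterations underlie the cumulant expansions of \citet{Barbour} and \citet{NP10}, and \citet{Ling} uses two successive resamplings for sums. Operator norms play a related role in \citet{Chatterjee}. Our point is that on statistics of bounded order every step costs only an operator norm, so the iteration can be continued until the smoothing scale disappears from the estimate. The lower bound needs a convex set that detects an arbitrary third moment tensor. We build it from nested log-partition functions, with one temperature for each scale of singular values of the tensor. The recursion has the form of Parisi's \citep{Guerra}, and we normalize it as in the Schr\"odinger problem \citep{Leonard}.

Throughout, $\la\cdot,\cdot\ra$ and $|\cdot|$ are the entrywise inner product and norm of vectors, matrices and tensors, and $\|G\|_p=(\E|G|^p)^{1/p}$. The operator norm is $\|\cdot\|_\op$, and $\Sym$ averages a tensor over all permutations of its indices. If $\phi_d$ is the density of $Z$, then $H_k=(-1)^k\nabla^k\phi_d/\phi_d$ is the $k$th Hermite tensor. For $t>0$, we write $A^t=\{x:\dist(x,A)\le t\}$ and $A^{-t}=\{x:\dist(x,A^c)>t\}$.

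Section~\ref{sec:main} states the general bounds, and Section~\ref{sec:app} applies them to M-estimators and $U$-statistics. Sections~\ref{sec:proofs} and~\ref{sec:other} contain the respective proofs. The auxiliary results are proved in Appendix~\ref{sec:appendix}.

\section{Main results}\label{sec:main}

Let $\xi'$ be an independent copy of $\xi=(\xi_1,\dots,\xi_n)$. For a statistic $G$, let $G^{\{i\}}$ be its value when $\xi_i$ is replaced by $\xi_i'$. Put $\Delta_iG=G^{\{i\}}-G$ and $\Delta G=(\Delta_1G,\dots,\Delta_nG)$. Thus $\Delta D$ is a $d\times n$ matrix. Define
\[
\rho_p:=\big\|\max_i|X_i|\big\|_p+\big\|\,\|\Delta D\|_\op\big\|_p .
\]
A statistic has \emph{order at most} $\ell$ if it is a sum of integrable functions, each depending on at most $\ell$ observations. Equivalently, its Hoeffding decomposition $G=\sum_{j\ge0}G_j$ has $G_j=0$ for $j>\ell$. Let
\[
\omega_\ell:=\min\{\|T-G\|_2:\ G\text{ has order at most }\ell\}.
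\]

\begin{theorem}\label{thm:upper}
For every $\eps\in(0,1/2)$ and every integer $\ell\ge2$, there are $p\ge4$ and $C>0$, depending only on $\eps$ and $\ell$, with the following property. If $T$ satisfies \eqref{eq:setup} and $\rho_p<\infty$, then
\[
d_c(T,Z)\le C(\kappa+\Err),\qquad\text{where}\qquad
\Err:=d^{1/4}\rho_p^{1-\eps}+\omega_2+d^{1/6}\omega_\ell^{2/3}.
\]
\end{theorem}

The leading term is of the right order for every statistic.

\begin{theorem}\label{thm:lower}
In the setting of Theorem~\ref{thm:upper},
\[
d_c(T,Z)\ge c\min\{1,\kappa\}-C\Err,
\]
where $c>0$ is an absolute constant.
\end{theorem}

Since $d_c$ is invariant under invertible affine maps, the two theorems give the following criterion for a general covariance matrix.

\begin{corollary}\label{cor:iff}
Consider a sequence of statistics $T=W+D$ as in \eqref{eq:setup}, of any dimensions, except that $\Sigma=\Var(W)$ is only assumed to be positive definite. Compute $\kappa$ and $\Err$ for $\Sigma^{-1/2}T$, with $\eps$ and $\ell$ fixed. If $\Err\to0$, then
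\[
d_c(T,\Sigma^{1/2}Z)\to0\quad\text{if and only if}\quad\kappa\to0 .
\]
\end{corollary}

\begin{remark}\label{rem:mu}
Both theorems remain true if $\kappa$ is replaced by $\mu:=|\mu_1|+|\mu_2|+|\mu_3|$, where
\[
\mu_1=\E D,\qquad \mu_2=2\Sym\E[D\otimes W],\qquad
\mu_3=\sum_i\E X_i^{\otimes3}+3\Sym\sum_{i\ne j}\E[D\otimes X_i\otimes X_j].
\]
This is the form that we prove first. It is convenient because changing $D$ by $R$ changes each $\mu_k$ by at most $C\|R\|_2$; see \eqref{eq:bessel}.
\end{remark}

\begin{remark}\label{rem:sharp}
The exponent $1/4$ in $\Err$ is optimal. Let $D=0$, and let $X_i$ be uniform on $\{\pm he_1,\dots,\pm he_d\}$ with $h=\sqrt{d/n}$, as in \citet{Zhai}. Then $\kappa=\omega_2=0$ and $\rho_p=h$. Let $d\to\infty$ with $\sqrt d\,h^2\to b>0$, so that $d\asymp n^{2/3}$.

Let $q$ be the piecewise linear interpolation of $t^2$ at the points of $h\mathbb Z$, and put $\bar q(x)=\sum_jq(x_j)$. Then $\bar q$ is convex and $\bar q(W)=|W|^2$, whereas $\bar q(Z)=|Z|^2+(1/6+o_\P(1))dh^2$. So the convex sets $\{|x|^2\le d\}$ and $\{\bar q\le d\}$ have equal probabilities under $W$. Their Gaussian measures tend to $1/2$ and $\Phi(-b/(6\sqrt2))$. Hence $d_c(W,Z)\not\to0$.
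\end{remark}

Theorem~\ref{thm:lower} rests on the next result, whose substance is the case $k=3$. It says that convex sets detect the first Edgeworth correction as well as arbitrary sets do, up to an absolute constant.

\begin{theorem}\label{thm:gauss}
There is an absolute constant $c>0$ such that, for all $d\ge1$, all $k\in\{1,2,3\}$ and every symmetric $k$-tensor $\Theta$ on $\R^d$,
\[
\sup_{A\in\mathcal A}\big|\E\big[\mathbf 1_A(Z)\la\Theta,H_k(Z)\ra\big]\big|\ge c|\Theta|.
\]
\end{theorem}

We do not know whether this holds for $k\ge4$ with a constant depending only on $k$.

\section{Applications}\label{sec:app}

In the first application the remainder may diverge. In the second it is small, and the point is the necessary and sufficient condition.

\subsection{M-estimators in generalized linear models}

Let $(x_i,y_i)$, $1\le i\le n$, be independent copies of $(x,y)$, with $x\in\R^d$. Let $\hat\theta$ be a statistic that solves
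\[
\sum_{i=1}^n\psi(\la x_i,\theta\ra,y_i)\,x_i=0
\]
whenever a solution exists. Least squares corresponds to $\psi(t,y)=t-y$, and logistic regression to $\psi(t,y)=e^t/(1+e^t)-y$. The model may be misspecified.

The normality of individual linear functionals of regression M-estimators in growing dimension goes back to \citet{Portnoy} and \citet{Mammen}. For the whole vector and all convex sets, \citet{CD} reach $d=o(n^{2/5})$ in generalized linear models with fixed design.

\begin{assumption}\label{ass:glm}
There are $K\ge1$ and $\theta_*\in\R^d$ with the following properties. Here $\psi,\psi',\psi''$ without arguments denote $\psi$ and its $t$-derivatives at $(\la x,\theta_*\ra,y)$.
\begin{enumerate}
\item[(i)] The function $\psi(\cdot,y)$ is nondecreasing, and its derivatives of orders one to four are bounded by $K$.
\item[(ii)] $\|\la x,v\ra\|_s\le K\sqrt s\,|v|$ and $\|\psi\|_s\le Ks$ for all $v\in\R^d$ and $s\ge1$.
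\item[(iii)] $\E[\psi x]=0$, $H:=\E[\psi'xx^\top]\succeq K^{-1}I_d$, and $\Sigma:=\E[\psi^2xx^\top]\succeq K^{-1}I_d$.
\end{enumerate}
\end{assumption}

Let $\Lambda=H^{-1}\Sigma H^{-1}$ be the sandwich covariance. The first-order bias, of the type computed by \citet{CoxSnell}, is
\[
b_n:=n^{-1/2}H^{-1}\E\Big[\Big(\psi\psi'\,x^\top H^{-1}x-\tfrac12\psi''\,x^\top\Lambda x\Big)x\Big].
\]

\begin{theorem}\label{thm:glm}
Under Assumption~\ref{ass:glm}, for every $\eps>0$ and all $n,d\ge1$,
\[
d_c\big(\sqrt n(\hat\theta-\theta_*)-b_n,\ \Lambda^{1/2}Z\big)\le C_{K,\eps}\,n^\eps\,\frac{d^{3/4}}{\sqrt n}.
\]
\end{theorem}

\begin{remark}
Let $d\le n^\gamma$ with $\gamma<2/3$. The bias-corrected estimator is then asymptotically Gaussian over all convex sets, and the uncorrected one is so exactly when $|b_n|\to0$. Note that $b_n=0$ for least squares if $\E[y\mid x]=\la x,\theta_*\ra$.

The exponent $2/3$ is optimal even for least squares with independent standard Gaussian design and noise. There $\sqrt n(\hat\theta-\theta_*)$ has the law of $Z(n/\chi^2_{n-d+1})^{1/2}$, with independent factors. If $d\asymp n^{2/3}$, its squared norm is $|Z|^2+(1+o_\P(1))d^2/n$. The shift is comparable to the standard deviation of $|Z|^2$, so the approximation fails on balls.
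\end{remark}

\subsection{Multivariate $U$-statistics}

Let $\xi_1,\dots,\xi_n$ be i.i.d., and let $h$ be a centered symmetric $\R^d$-valued kernel of fixed degree $m\ge1$. Put $h_1(\xi_1)=\E[h(\xi_1,\dots,\xi_m)\mid\xi_1]$, and normalize so that $\Var h_1(\xi_1)=I_d$. Let
\[
T=\frac{\sqrt n}{m}\binom nm^{-1}\sum_{i_1<\dots<i_m}h(\xi_{i_1},\dots,\xi_{i_m}),\qquad
\beta=\E\la h_1(\xi_1),h_1(\xi_1')\ra^3 .
\]
For $m=1$, $T$ is a normalized sample mean. The number $\beta=|\E h_1(\xi_1)^{\otimes3}|^2$ is the multivariate skewness of \citet{Mardia}.

\begin{theorem}\label{thm:U}
Suppose that $\|h\|_s\le K_s\sqrt d$ for every $s\ge2$. Then, for every $\eps>0$,
\[
c\min\big\{1,\sqrt{\beta/n}\big\}-Cn^\eps\frac{d^{3/4}}{\sqrt n}\ \le\ d_c(T,Z)\ \le\ C\sqrt{\beta/n}+Cn^\eps\frac{d^{3/4}}{\sqrt n},
\]
where $c>0$ is absolute and $C$ depends only on $\eps$, $m$ and $(K_s)$. In particular, if $d\le n^\gamma$ with $\gamma<2/3$, then $d_c(T,Z)\to0$ if and only if $\beta=o(n)$.
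\end{theorem}

\begin{remark}
Both outcomes occur for $n^{1/2}\le d\le n^\gamma$. Centrally symmetric laws have $\beta=0$. The uniform law on the vertices of a regular simplex has $\beta=d(d-1)$, which accounts for the rate $d/\sqrt n$ in the example of \citet{Zhilova}.
\end{remark}

\section{Proof of main results}\label{sec:proofs}

We first collect the tools, then deduce Theorems~\ref{thm:upper} and~\ref{thm:lower}, and finally prove Theorem~\ref{thm:gauss}.

\subsection{Preliminary lemmas and propositions}

Let $\E_i$ denote integration over $\xi_i$, and $\E'$ integration over $\xi'$. The vectors $Z',Z''$ are independent standard Gaussian vectors, independent of everything else. The first lemma is known. The other results of this subsection are proved in Appendix~\ref{sec:appendix}.

\begin{lemma}[\citealp{Ball}; \citealp{Raic}]\label{lem:ball}
For $A\in\mathcal A$ and $t>0$, $\P(Z\in A^t\setminus A^{-t})\le Cd^{1/4}t$, where $C$ is absolute.
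\end{lemma}

Combining this with Chebyshev's inequality and optimizing over $t$, we get, for any random vectors $T$ and $\tilde T$,
\begin{equation}\label{eq:crude}
|d_c(T,Z)-d_c(\tilde T,Z)|\le Cd^{1/6}\|T-\tilde T\|_2^{2/3}.
\end{equation}
Gaussian noise can be removed far more cheaply than \eqref{eq:crude} suggests.

\begin{lemma}\label{lem:smooth}
There is an absolute constant $C$ such that, for every random vector $T$ in $\R^d$ and $0<\sigma\le d^{-1/4}$,
\[
d_c(T,Z)\le3\,\dtv(T+\sigma Z',Z+\sigma Z')+Cd^{1/4}\sigma\log(e/\sigma).
\]
\end{lemma}

The following moment inequalities are standard in substance.

\begin{lemma}\label{lem:moments}
Let $s\ge2$, and let $G,Y_1,\dots,Y_n$ be statistics with values in a Euclidean space. The following hold with $C$ depending only on $s$ and $q$.
\begin{enumerate}
\item[(a)] $\|G-\E G\|_s\le C\|\Delta G\|_s$.
\item[(b)] If $G$ has order at most $q$, then $\|\Delta G\|_s+\max_j\|G_j\|_s\le C\|G\|_s$.
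\item[(c)] If each $Y_i$ has order at most $q$ and $\E_iY_i=0$, then $\|\sum_iY_i\|_s\le C\|(\sum_i|\Delta_iY_i|^2)^{1/2}\|_s$.
\item[(d)] Under \eqref{eq:setup}, if $\rho_s\le d^{-1/4}$, then $\big\|\,\|(X_1,\dots,X_n)\|_\op\big\|_s\le C$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:reduce}
Assume \eqref{eq:setup}.
\begin{enumerate}
\item[(a)] If $\rho_4\le d^{-1/4}$, then $|\kappa-\mu|\le C\sqrt d\,\rho_4^2$, where $C$ is absolute.
\item[(b)] Let $p\ge4$, and let $\tilde\rho_p$ be the value of $\rho_p$ for $\tilde T=W+\sum_{j\le\ell}D_j$. Then $\tilde\rho_p\le C_{p,\ell}\,d^{1/p}\rho_p$.
\end{enumerate}
\end{lemma}

Let $\mathcal Sg(x)=\la x,\nabla g(x)\ra-\tr\nabla^2g(x)$ be the Stein operator. Let $\mathcal G_\sigma$ be the class of smooth functions $g:\R^d\to\R$ such that
\[
\sup_x|\nabla^kg(x)|\le\sqrt{k!}\,\sigma^{1-k}\qquad\text{for all }k\ge1 .
\]
The key feature of the next proposition is that its bounds contain no negative power of $\sigma$.

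\begin{proposition}\label{prop:stein}
Let $\eps\in(0,1/2)$ and $\ell\ge2$, and let $p$ be sufficiently large in terms of $\eps$ and $\ell$. Suppose that $T$ satisfies \eqref{eq:setup}, has order at most $\ell$, and has $\rho:=\rho_p\le d^{-1/4}$. Put $\sigma=\rho^{1-\eps}$. Then every $g\in\mathcal G_\sigma$ satisfies $|\E\nabla^kg(T)|\le C$ for $k=1,2,3$, and
\[
\bigg|\E\mathcal Sg(T)-\sum_{k=1}^3\frac{\la\mu_k,\E\nabla^kg(T)\ra}{(k-1)!}\bigg|\le C\big(\sqrt d\,\rho^2+\omega_2\big),
\]
where $C$ depends only on $\eps$, $\ell$ and $p$.
\end{proposition}

\subsection{Proofs of Theorems~\ref{thm:upper} and~\ref{thm:lower}}

The two proofs share a reduction. Fix $p\ge16/\eps$ large enough for Proposition~\ref{prop:stein} with $\eps/4$ in place of $\eps$. We may assume that $\Err$ is smaller than any prescribed constant depending on $\eps$ and $\ell$, since otherwise both theorems are trivial. Then $d\le\rho_p^{-4}$, and Lemma~\ref{lem:reduce}(b) gives $\tilde\rho_p\le C\rho_p^{1-\eps/4}$. Hence $\sigma:=\tilde\rho_p^{\,1-\eps/4}$ satisfies
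\begin{equation}\label{eq:sigma}
\tilde\rho_p\le\sigma\le d^{-1/4},\qquad d^{1/4}\sigma\log(e/\sigma)\le C\Err .
\end{equation}
The statistics $T$ and $\tilde T$ have the same tensors $\mu_k$. Also $\|T-\tilde T\|_2=\omega_\ell$, and passing to $\tilde T$ does not increase $\omega_2$. By \eqref{eq:crude} and Lemma~\ref{lem:reduce}(a), it suffices to prove both bounds for $\tilde T$, with $\mu$ in place of $\kappa$.

For measurable $f$ with $|f|\le1$ and $0\le a<1$, let $f_a(x)=\E f(ax+\sqrt{1-a^2}Z)$. Differentiating the Gaussian kernel and using Bessel's inequality gives
\begin{equation}\label{eq:OU}
|\nabla^kf_a|\le\sqrt{k!}\,\Big(\frac a{\sqrt{1-a^2}}\Big)^k,\qquad \partial_af_a=\frac1a\,\mathcal Sf_a .
\end{equation}
Put $a_\sigma=(1+\sigma^2)^{-1/2}>1/2$. For $0<t\le a_\sigma$, the function $t^{-1}\sqrt{1-t^2}\,f_t$ belongs to $\mathcal G_\sigma$. Since $(1-t^2)^{-1/2}$ is integrable on $(0,1)$, Proposition~\ref{prop:stein} gives, for $a\le a_\sigma$,
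\begin{equation}\label{eq:master}
\bigg|\E f_a(\tilde T)-\E f(Z)-\sum_{k=1}^3\frac1{(k-1)!}\int_0^a\la\mu_k,\E\nabla^kf_t(\tilde T)\ra\frac{dt}t\bigg|\le C\Err .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
By Proposition~\ref{prop:stein}, $|\E\nabla^kf_t(\tilde T)|\le Ct/\sqrt{1-t^2}$ for $k\le3$ and $t\le a_\sigma$. Taking $a=a_\sigma$ in \eqref{eq:master} and the supremum over $f$, we obtain
\[
\dtv(\tilde T+\sigma Z',Z+\sigma Z')\le C(\mu+\Err).
\]
Lemma~\ref{lem:smooth} and \eqref{eq:sigma} finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Here $C_0\ge1\ge c_0>0$ denote absolute constants. Put $\mu(a)=\sum_{k=1}^3a^k|\mu_k|$. By \eqref{eq:OU} and \eqref{eq:master},
\begin{equation}\label{eq:first}
|\E f_a(\tilde T)-\E f(Z)|\le C_0\mu(a)+C\Err,\qquad a\le1/2 .
\end{equation}
For $t\le1/4$ we have $f_t=(f_{1/2})_{2t}$. Thus $\la\mu_k,\nabla^kf_t\ra=(2t)^kh_{2t}$, where $h=\la\mu_k,\nabla^kf_{1/2}\ra$. This function satisfies $|h|\le C_0|\mu_k|$ and $\E h(Z)=2^{-k}\E[f(Z)\la\mu_k,H_k(Z)\ra]$. Apply \eqref{eq:first} to $h$, and substitute the result into \eqref{eq:master}. For $a\le1/4$ with $\mu(a)\le1$, this gives
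\begin{equation}\label{eq:second}
\bigg|\E f_a(\tilde T)-\E f(Z)-\sum_{k=1}^3\frac{a^k}{k!}\E\big[f(Z)\la\mu_k,H_k(Z)\ra\big]\bigg|\le C_0\mu(a)^2+C\Err .
\end{equation}

Let $b\le1/4$ with $\mu(b)\le1$, and choose $k$ with $b^k|\mu_k|\ge\mu(b)/3$. Let $f=\mathbf 1_A$, where $A$ attains half the supremum in Theorem~\ref{thm:gauss} for $\Theta=\mu_k$. All norms on polynomials of degree at most three are equivalent. So the sum in \eqref{eq:second} has absolute value at least $c_0\mu(b)$ for some $a\in[0,b]$. On the other hand, conditioning on the added Gaussian vector shows that
\[
|\E f_a(\tilde T)-\E f(Z)|=|\E f_a(\tilde T)-\E f_a(Z)|\le d_c(\tilde T,Z).
\]
Therefore $d_c(\tilde T,Z)\ge c_0\mu(b)-C_0\mu(b)^2-C\Err$. Choose $b$ so that $\mu(b)=\min\{\mu(1/4),c_0/(2C_0)\}$, and note that $\mu(1/4)\ge\mu/64$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:gauss}}\label{sec:gauss}

All constants in this subsection are absolute. Assume $|\Theta|=1$, and put $P=\la\Theta,H_k\ra$.

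\smallskip\noindent{\it (i) Reduction to a convex function.}
It suffices to find a convex $F$ with $\Var F(Z)\le1$ and $|\E F(Z)P(Z)|\ge c$. To see this, center $F$ and truncate it at $\pm L$. The truncated function is $L-\int_{-L}^L\mathbf 1\{F\le t\}\,dt$. The truncation changes $\E FP$ by at most
\[
\|F\|_2\,\|P\|_4\,\P(|F|>L)^{1/4}\le CL^{-1/2}.
\]
For a large absolute $L$, one of the convex sets $\{F\le t\}$ therefore has the required property.

For $k=1$, take $F=P$. For $k=2$, take $F(x)=\la\Theta_\pm x,x\ra/2$, where $\Theta_\pm$ is the larger in norm of the positive and negative parts of $\Theta$.

For $k=3$, let $x,y,z$ be independent standard Gaussian vectors. We shall construct a convex $F$ on $\R^{3d}$ such that
\begin{equation}\label{eq:goal}
\E|\nabla F(x,y,z)|^2\le1,\qquad \E[F(x,y,z)\,\Theta(x,y,z)]\ge c .
\end{equation}
This is enough. For signs $\varsigma\in\{\pm1\}^3$, put $Z_\varsigma=(\varsigma_1x+\varsigma_2y+\varsigma_3z)/\sqrt3$. The average of $\varsigma_1\varsigma_2\varsigma_3P(Z_\varsigma)$ over $\varsigma$ is $(2/\sqrt3)\Theta(x,y,z)$. Hence $|\E FP(Z_\varsigma)|\ge c$ for some $\varsigma$. The conditional expectation $\E[F\mid Z_\varsigma]$ is a convex function of $Z_\varsigma$, and its variance is at most one by the Poincar\'e inequality.

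\smallskip\noindent{\it (ii) Scales of the tensor.}
Choose an orthonormal basis in which
\begin{equation}\label{eq:sv}
|\Theta(v,\cdot,\cdot)|^2=\sum_i\lambda_i^2v_i^2\qquad\text{for all }v .
\end{equation}
Then $\sum_i\lambda_i^2=1$, and we may discard the coordinates with $\lambda_i=0$. Say that $i$ has \emph{level} $J$ if $2^{-J-1}<\lambda_i\le2^{-J}$, and then put $s_i=2^{-J}$. The levels lie in $\{0,\dots,N\}$ for some $N$. Let $\Theta^\triangle$ keep the entries $\Theta_{ijk}$ with $s_i\ge s_j\ge s_k$, the others being set to zero. By symmetry, $1/6\le|\Theta^\triangle|^2\le1$.

Write $w=(x,y)\in\R^{2d}$. Each of its $2d$ indices inherits a level and a weight $s_i$. Let $S$ be the diagonal matrix of these weights, so that $|S|^2\le8$. Order the indices by increasing level, with the $x$-indices first within each level. For $v=(v',v'')\in\R^{2d}$, define
\[
Q(v)=\Theta^\triangle(v',v'',\cdot)\in\R^d .
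\]
We need the following stability property, which is proved in Appendix~\ref{sec:stab}.

\begin{lemma}\label{lem:stab}
Let $v$ and $v^\circ$ be random vectors in $[-1,1]^{2d}$, each with i.i.d.\ symmetric coordinates. Suppose that each $v_i^\circ$ is independent of $(v_j,v_j^\circ)_{j<i}$. Then
\[
\|Q(v)-Q(v^\circ)\|_2\le10\,\|S(v-v^\circ)\|_2^{1/2}.
\]
\end{lemma}

\noindent{\it (iii) Construction of $F$.}
Fix $\alpha=1/4$ and $\delta\in(0,1/2)$. For $u\in\{\pm1\}^{2d}$, let $u_J$ denote its coordinates of level $J$. Given a function $\vartheta$ on $\{\pm1\}^{2d}$, define
\[
V_N=\alpha\la Su,w\ra+\delta\la Q(u),z\ra-\vartheta(u),\qquad
V_{J-1}=2^{-J}\log\operatorname*{avg}_{u_J}\exp(2^JV_J)\quad(0\le J\le N),
\]
where the average is over all values of $u_J$. Each $V_J$ is a function of $(w,z,u_{\le J})$ that is convex in $(w,z)$. Let $F=V_{-1}$.

Given the Gaussian vector $(w,z)$, draw $u_0,\dots,u_N$ successively, giving $u_J$ the conditional density $\exp\{2^J(V_J-V_{J-1})\}$ with respect to the uniform law. Let $\F_J$ be generated by $(w,z,u_{\le J})$, with $\F_{-1}$ generated by $(w,z)$. Differentiating the recursion in $(w,z)$ gives
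\begin{equation}\label{eq:grad}
\nabla V_J=\E\big[(\alpha Su,\ \delta Q(u))\mid\F_J\big],\qquad -1\le J\le N .
\end{equation}
In the same way, $\partial\,\E F/\partial\vartheta(v)=-\P(u=v)$. Moreover, $\E F\ge-\min\vartheta-2d\log2$. So $\E F$ attains its minimum over the functions $\vartheta$ with $\sum_v\vartheta(v)=0$. Fix a minimizer. There all the partial derivatives are equal, which means that \emph{$u$ is uniformly distributed}. In particular, $\E|Q(u)|^2\le1$, and \eqref{eq:grad} gives $\E|\nabla F|^2\le8\alpha^2+\delta^2\le1$.

\smallskip\noindent{\it (iv) An entropy estimate.}
Put $t_i=\tanh(\alpha w_i)$. We compare the law of $(w,z,u)$ with the \emph{reference law} under which $(w,z)$ is standard Gaussian and, given $(w,z)$, the $u_i$ are independent with means $t_i$. Under the reference law, $u$ is also uniform. On $\F_I$, the density of our law with respect to the reference law is $\exp(\sum_{J\le I}\varphi_J)$, where
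\[
\varphi_J=2^J(V_J-V_{J-1})-\sum_{i\text{ of level }J}\big(\alpha u_iw_i-\log\cosh(\alpha w_i)\big).
\]
Let $h_I$ be the relative entropy of the two laws on $\F_I$, so that $h_{-1}=0$. We claim that
\begin{equation}\label{eq:entropy}
\mathcal H:=\sum_{I=0}^N4^{-I}h_I\le2\delta^2 .
\end{equation}

For $i$ of level $J$, put $e_i=\E[u_i\mid\F_{J-1}]-t_i$. Relative entropy with respect to a product measure is superadditive, so Pinsker's inequality gives $\E|e_J|^2\le2(h_J-h_{J-1})\le2h_J$. Hence
\begin{equation}\label{eq:drift}
\E|Se|^2\le2\mathcal H .
\end{equation}
Consider the martingale $M_J=\E[(\alpha Se,\delta Q(u))\mid\F_J]$. By \eqref{eq:grad},
\begin{equation}\label{eq:score}
\nabla\varphi_J=2^J(M_J-M_{J-1})-\alpha e_J ,
\end{equation}
where $e_J$ is extended by zeros. Indeed, both sides vanish on the $w$-coordinates of level less than $J$, and both equal $-\alpha e_i$ on those of level $J$. On all other coordinates, $\nabla V_J-\nabla V_{J-1}=M_J-M_{J-1}$.

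Under the reference law, the conditional density of $(w,z)$ given $u_{\le I}$ is the Gaussian density times a log-concave function. It therefore satisfies the logarithmic Sobolev inequality with the Gaussian constant \citep{BE}. Since $u_{\le I}$ has the same distribution under both laws, $h_I$ is the average of the conditional relative entropies. By \eqref{eq:score} and the orthogonality of martingale increments,
\[
h_I\le\frac12\,\E\Big|\sum_{J\le I}\nabla\varphi_J\Big|^2\le\sum_{J\le I}\Big(4^J\E|M_J-M_{J-1}|^2+\alpha^2\E|e_J|^2\Big).
\]
Multiply by $4^{-I}$, sum over $I$, and use \eqref{eq:drift}. This gives
\[
\mathcal H\le\frac43\big(\E|M_N|^2+\alpha^2\E|Se|^2\big)\le\frac43\big(\delta^2+2\alpha^2\E|Se|^2\big)\le\frac43\delta^2+\frac13\mathcal H ,
\]
which proves \eqref{eq:entropy}.

\smallskip\noindent{\it (v) The correlation.}
Let $\hat u$ be a conditionally independent copy of $u$ given $(w,z)$, and put $\zeta_i=(t_i,u_i,\hat u_i)$. Under the reference law, the corresponding triples are i.i.d.\ with some law $\nu$. Let $k_i$ be the expected relative entropy, with respect to $\nu$, of the conditional law of $\zeta_i$ given $(\zeta_j)_{j<i}$. By the chain rule and data processing, the $k_i$ of level at most $I$ sum to at most $2h_I$. Thus $\sum_is_i^2k_i\le4\delta^2$.

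Following \citet{Marton}, couple these conditional laws maximally with $\nu$, one index at a time. This yields triples $\zeta_i^\circ=(t_i^\circ,u_i^\circ,\hat u_i^\circ)$ of law $\nu$, each independent of $(\zeta_j,\zeta_j^\circ)_{j<i}$, with $\P(\zeta_i\ne\zeta_i^\circ)\le\sqrt{k_i/2}$. By Cauchy--Schwarz,
\[
\sum_is_i^2\,\P(\zeta_i\ne\zeta_i^\circ)\le4\delta .
\]
Each $v\in\{t,u,\hat u\}$ has i.i.d.\ symmetric coordinates and satisfies $\E|S(v-v^\circ)|^2\le16\delta$. By Lemma~\ref{lem:stab}, $\|Q(v)-Q(v^\circ)\|_2\le20\delta^{1/4}$. Also $\|Q(v)\|_2\le1$ and $\|Q(v^\circ)\|_2\le1$. Consequently,
\begin{equation}\label{eq:replica}
\big\|\E[Q(u)\mid w,z]-Q(t)\big\|_2^2=\E\la Q(u)-Q(t),\,Q(\hat u)-Q(t)\ra\le C\delta^{1/4},
\end{equation}
because the same expectation for $\zeta^\circ$ is zero by the bilinearity of $Q$.

Let $m=\E[w_1\tanh(\alpha w_1)]>0$. Gaussian integration by parts in $z$, followed by \eqref{eq:grad} and \eqref{eq:replica}, gives
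\begin{align*}
\E[F\,\Theta(x,y,z)]&=\delta\,\E\la Q(u),\Theta(x,y,\cdot)\ra\\
&\ge\delta\big(\E\la Q(t),\Theta(x,y,\cdot)\ra-C\delta^{1/8}\big)
=\delta\big(m^2|\Theta^\triangle|^2-C\delta^{1/8}\big).
\end{align*}
Since $|\Theta^\triangle|^2\ge1/6$, a small absolute $\delta$ gives \eqref{eq:goal}. \qed

\section{Proofs of other results}\label{sec:other}

\subsection{Proof of Theorem~\ref{thm:glm}}

Put $r=\sqrt{d/n}$. We may assume that $\eps<1/2$, that $n$ is large, and that $\sqrt d\,r^2\le n^{-2\eps}$, since the other cases follow or are trivial. After an affine change of parameter, we may also assume that $\theta_*=0$ and $H=I_d$. The estimating function becomes
\[
\Psi(\theta)=\frac1n\sum_j\psi_j(\la x_j,\theta\ra)\,x_j,
\]
where $\psi_j$ is a translate of $\psi(\cdot,y_j)$. The eigenvalues of $\Sigma$ are bounded above and below. Set
\[
\eta_j=\psi_j(0)x_j,\qquad\theta_1=-\Psi(0),\qquad \theta_1^{(j)}=\theta_1+\eta_j/n,\qquad\hat H=\nabla\Psi(0).
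\]
Note that $\theta_1^{(j)}$ is independent of the $j$th observation.

Write $U\prec V$ if $\P(|U|>n^\tau V)=O(n^{-\gamma})$ for all $\tau,\gamma>0$. When $U$ and $V$ depend on parameters, the inequality is meant to hold for all their values simultaneously. Bernstein's inequality, a net of the unit sphere \citep[Chapter~4]{Vershynin} and a union bound over $J\subset\{1,\dots,n\}$ give
\[
|\psi_j(0)|\prec1,\qquad\|\hat H-I_d\|_\op\prec r,\qquad\sup_{|v|=1}\sum_{j\in J}\la x_j,v\ra^2\prec d+|J| .
\]
In particular $|x_j|\prec\sqrt d$, and for a unit vector $v$ the $k$th largest of the numbers $\la x_j,v\ra^2$ is $\prec1+d/k$. So, for all scalars $c_j$ and vectors $v$,
\begin{equation}\label{eq:design}
\Big|\frac1n\sum_jc_jx_j\Big|^2\prec\frac1n\sum_jc_j^2,\qquad\frac1n\sum_j\la x_j,v\ra^4\prec\Big(1+\frac{d^2}n\Big)|v|^4 .
\end{equation}
Let $[\theta]=|\theta|+\max_j|\la x_j,\theta\ra|$, and let $\Psi_k$ be the Taylor polynomial of $\Psi$ of degree $k\le3$ at zero. Then
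\begin{equation}\label{eq:taylorPsi}
\|\nabla\Psi(\theta)-I_d\|_\op\prec r+[\theta],\qquad|\Psi(\theta)-\Psi_k(\theta)|\prec[\theta]^{k+1}.
\end{equation}
Lemma~\ref{lem:moments}(a) gives $\|\theta_1\|_s\le C_sr$ for all $s$. Comparing $\theta_1$ with $\theta_1^{(j)}$, we get $[\theta_1]\prec r$.

\smallskip\noindent{\it (i) Localization.}
Let $B$ be the ball of radius $n^\eps r^2$ about $\theta_1$. On $B$ we have $[\theta]\prec n^{-\eps}$, and \eqref{eq:taylorPsi} gives $|\Psi(\theta_1)|\prec r^2$. Outside an event of probability $O(n^{-\gamma})$ for every $\gamma$, the map $\theta\mapsto\theta-\Psi(\theta)$ is therefore a $1/2$-contraction of $B$ into itself. Its fixed point is the only zero of $\Psi$, because $\Psi$ is the gradient of a convex function that is strictly convex near that point. Hence $|\hat\theta-\theta_1|\prec r^2$.

We replace $\hat\theta$ by $\hat\theta\mathbf 1\{|\hat\theta|\le1\}$, which changes $d_c$ negligibly. All statistics whose $L_s$ norms are taken below then have moments of polynomial size. So their $\prec$ bounds also hold for these norms.

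\smallskip\noindent{\it (ii) Replacement differences.}
Since $|\Delta_i\theta_1|\prec\sqrt d/n\le r^2$, all the points $\hat\theta^{\{i\}}$ lie in $B$ outside a negligible event. Subtracting the equation that $\hat\theta^{\{i\}}$ solves gives
\begin{equation}\label{eq:loo}
\Psi(\hat\theta^{\{i\}})=\Delta_i\theta_1+\frac{c_ix_i-c_i'x_i'}n,\qquad
|c_i|\le K|\la x_i,\hat\theta^{\{i\}}\ra|,\quad|c_i'|\le K|\la x_i',\hat\theta^{\{i\}}\ra| .
\end{equation}
By (i) and symmetry, $c_i,c_i'\prec1$. Hence $|\Delta_i\hat\theta|\prec|\Psi(\hat\theta^{\{i\}})|\prec\sqrt d/n$. Since $x_i$ is independent of $\hat\theta^{\{i\}}$, we have $\la x_i,\hat\theta^{\{i\}}\ra\prec r$. It follows that $[\hat\theta]\prec r$, and then by symmetry that $c_i,c_i'\prec r$.

By Taylor's formula, the left side of \eqref{eq:loo} equals $\nabla\Psi(\hat\theta)\Delta_i\hat\theta+q_i$. By \eqref{eq:design},
\[
|q_i|\prec(1+d/\sqrt n)\,d/n^2=(r+\sqrt d\,r^2)\,r/n\le2r/n .
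\]
The matrices with columns $q_i$ and $(c_ix_i-c_i'x_i')/n$ thus have operator norms $\prec r/\sqrt n$. Moreover, $\|\Delta\theta_1\|_\op\prec n^{-1/2}$ and $\|\nabla\Psi(\hat\theta)-I_d\|_\op\prec r$. Hence $\|\Delta(\hat\theta-\theta_1)\|_\op\prec r/\sqrt n$. For
\[
T=\Sigma^{-1/2}(\sqrt n\,\hat\theta-b_n),\qquad X_i=-n^{-1/2}\Sigma^{-1/2}\eta_i,
\]
we conclude that $\rho_p\prec r$ for every fixed $p$.

\smallskip\noindent{\it (iii) Approximation by statistics of bounded order.}
Let $\theta_2=\theta_1-\Psi_2(\theta_1)$ and $\theta_3=\theta_2-\Psi_3(\theta_2)$. They have orders at most $3$ and $10$. If $[\theta]\prec r$, then \eqref{eq:taylorPsi} gives
\[
|\theta-\Psi_k(\theta)-\hat\theta|\prec r|\theta-\hat\theta|+r^{k+1}.
\]
Thus $|\theta_2-\hat\theta|\prec r^3$. Hence $[\theta_2]\prec r+\sqrt d\,r^3\prec r$, and so $|\theta_3-\hat\theta|\prec r^4$. Therefore $\omega_{10}\prec\sqrt d\,r^3$.

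Put $A_j=\psi_j''(0)x_j^{\otimes3}$ and $A=\E A_j$, so that $|A(v,v',\cdot)|\le C|v||v'|$. We have
\[
\theta_2=\theta_1+(I_d-\hat H)\theta_1-\frac12A(\theta_1,\theta_1,\cdot)-\frac1{2n}\sum_j(A_j-A)(\theta_1,\theta_1,\cdot).
\]
Replacing $\theta_1$ by $\theta_1^{(j)}$ in the $j$th summand changes the last term by $\prec r^3$, by \eqref{eq:design}. The new summands $Y_j$ have order at most three, with $\E_jY_j=0$ and $\|Y_j\|_2\le C\sqrt d\,r^2$. By Lemma~\ref{lem:moments}(c), the last term has $L_2$ norm $\prec r^3$.

The two middle terms add up to $n^{-2}\sum_{j,k}\chi_{jk}$, where
\[
\chi_{jk}=\big(\psi_j'(0)x_jx_j^\top-I_d\big)\eta_k-\tfrac12A(\eta_j,\eta_k,\cdot).
\]
Since $\E\chi_{jj}=\sqrt n\,b_n$ and $\|\chi_{jj}\|_2\le Cd^{3/2}$, we obtain
\begin{equation}\label{eq:quadratic}
\Big\|D-n^{-3/2}\Sigma^{-1/2}\sum_{j\ne k}\chi_{jk}\Big\|_2\prec\sqrt d\,r^2 .
\end{equation}

\smallskip\noindent{\it (iv) The three moments.}
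For $j\ne k$ we have $\E_j\chi_{jk}=\E_k\chi_{jk}=0$. By \eqref{eq:quadratic} and Remark~\ref{rem:mu}, $\omega_2+|\mu_1|+|\mu_2|\prec\sqrt d\,r^2$ and
\[
|\mu_3|\prec\sqrt d\,r^2+n^{-1/2}\big(|\E[\psi^3x^{\otimes3}]|+|\E[\psi\psi'x^{\otimes3}]|+|\E[\psi''x^{\otimes3}]|\big).
\]
For any scalar function $c$ of $(x,y)$ with $\|c\|_2\le C$,
\[
|\E[c\,x^{\otimes3}]|^2=\E\big[c(x_1,y_1)c(x_2,y_2)\la x_1,x_2\ra^3\big]\le C\|\la x_1,x_2\ra\|_6^3\le Cd^{3/2}.
\]
So $\mu\prec d^{1/4}r=d^{3/4}/\sqrt n$. With $\ell=10$, we also have $\Err\prec d^{1/4}r^{1-\eps}+\sqrt d\,r^2\le2n^{\eps/2}d^{1/4}r$. Theorem~\ref{thm:upper} completes the proof. \qed

\subsection{Proof of Theorem~\ref{thm:U}}

We may assume $\eps<1/2$. Take $X_i=h_1(\xi_i)/\sqrt n$. Then $D=\sum_{j=2}^mD_j$, where $D_j$ is a multiple $O(n^{1/2-j})$ of a sum, over $j$-tuples of distinct indices, of a completely degenerate kernel of $L_p$ norm $O(\sqrt d)$. Applying Lemma~\ref{lem:moments}(a) and Minkowski's inequality $j$ times bounds the $L_p$ norm of this sum by $Cn^{j/2}\sqrt d$. Hence $\|D\|_p\le C\sqrt{d/n}$, and Lemma~\ref{lem:moments}(b) gives $\|\Delta D\|_p\le C\sqrt{d/n}$.

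It follows that $\rho_p\le Cn^{1/p}\sqrt{d/n}$ and $\omega_2\le C\sqrt{d/n}$, while $\omega_\ell=0$ for $\ell=\max\{m,2\}$. Since $p\ge2/\eps$, we get $\Err\le Cn^\eps d^{3/4}/\sqrt n$. Finally, Remark~\ref{rem:mu} gives $|\mu-\sqrt{\beta/n}|\le C\|D\|_2$. The result follows from Theorems~\ref{thm:upper} and~\ref{thm:lower}. \qed

\appendix
\section{Additional details for the proofs of the main results}\label{sec:appendix}

\subsection{Proof of Proposition~\ref{prop:stein}}

For a statistic $G$ with values in $k$-tensors, $k\ge1$, write
\[
\mathcal L(G)=\E\la G,\nabla^kg(T)\ra .
\]
Below, constants and the exponent $s$ may change from line to line. They depend only on $\eps$, $\ell$, the ranks and orders of the tensors involved, and the stage of the induction in (ii). Each estimate holds once $p$ is large enough in terms of the same quantities. Only finitely many estimates are used in the end, and this fixes $p$.

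Put
\[
M_1=\|(X_i)_{i\le n}\|_\op+\|(X_i')_{i\le n}\|_\op+\|\Delta D\|_\op,\qquad
M_2=\max_i|X_i|+\max_i|X_i'|+\|\Delta D\|_\op .
\]
Then $\|M_1\|_p\le C$ by Lemma~\ref{lem:moments}(d), and $\|M_2\|_p\le2\rho$. We repeatedly use the fact that, for vectors $a_i$ and tensors $b_i$,
\begin{equation}\label{eq:opF}
\Big|\sum_ib_i\otimes a_i\Big|\le\|(a_1,\dots,a_n)\|_\op\Big(\sum_i|b_i|^2\Big)^{1/2}.
\end{equation}

\smallskip\noindent{\it (i) A Taylor expansion.}
Let $B_i$ be $k$-tensors depending on $(\xi,\xi_i')$, of order at most $q$ in $\xi$, and let $|B|^2=\sum_i|B_i|^2$. Define
\[
R_0=\E'\sum_iB_i\otimes\Delta_iW,\qquad R_1=\E'\sum_iB_i\otimes\Delta_iD,\qquad
R_j=\frac1{j!}\,\E'\sum_iB_i\otimes(\Delta_iT)^{\otimes j}\quad(j\ge2).
\]
The order of $R_j$ is at most $q+(j+1)\ell$. By \eqref{eq:opF} and H\"older's inequality,
\begin{equation}\label{eq:Rj}
\|R_0\|_s\le C\|B\|_{2s},\qquad\|R_1\|_s\le C\rho\|B\|_{2s},\qquad\|R_j\|_s\le C\rho^{j-1}\|B\|_{2s}\quad(j\ge2).
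\end{equation}
With $m=\lceil(k+4)/\eps\rceil$, Taylor's formula at $T$ gives
\begin{equation}\label{eq:taylor}
\sum_i\E\big\la B_i,\Delta_i\{\nabla^kg(T)\}\big\ra=\sum_{j=0}^m\mathcal L(R_j)+O(\rho^2\|B\|_2).
\end{equation}
Indeed, the Taylor remainder is at most
\[
C\sigma^{-k-m}\,\E\sum_i|B_i||\Delta_iT|^{m+1}\le C\sigma^{-k-m}\sqrt d\;\E\big[|B|M_1M_2^m\big]\le C\rho^{\eps m-k-2}\|B\|_2,
\]
where we used $\sqrt d\le\rho^{-2}$ and $\rho/\sigma=\rho^\eps$.

\smallskip\noindent{\it (ii) Removing the smoothing scale.}
We claim that every $k$-tensor $G$ of order at most $q$ satisfies
\begin{equation}\label{eq:regular}
|\mathcal L(G)|\le C\|G\|_s .
\end{equation}
We prove by induction on the integer $a\ge0$ that, for all $k$ and $q$,
\begin{equation}\label{eq:induction}
|\mathcal L(G)|\le C\|G\|_s\big(1+\sigma^{1-k}\rho^{a\eps}\big).
\end{equation}
Any $a\ge k/\eps$ then gives \eqref{eq:regular}. For $a=0$, and for $k=1$, \eqref{eq:induction} follows from the definition of $\mathcal G_\sigma$.

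Let $k\ge2$, and let $G[v]$ denote the contraction of the last index of $G$ with $v$. Apply (i) to the $(k-1)$-tensors $B_i=G[X_i']$. Then $|B|\le M_1|G|$, and $R_0=G$ because $\sum_i\Var(X_i)=I_d$. Using $\E X_i'=0$ and exchanging $\xi_i$ with $\xi_i'$, we see that the left side of \eqref{eq:taylor} equals $\mathcal L(G^*)$, where
\[
G^*=\sum_iY_i,\qquad Y_i=(\E_iG)[X_i].
\]
Thus
\begin{equation}\label{eq:ibp}
\mathcal L(G)=\mathcal L(G^*)-\sum_{j=1}^m\mathcal L(R_j)+O(\rho^2\|G\|_4).
\end{equation}
Each $Y_i$ has order at most $q+1$, and $\E_iY_i=0$. Since $\E_iG=G+\E'\Delta_iG$,
\[
\Big(\sum_i|\Delta_iY_i|^2\Big)^{1/2}=\Big(\sum_i\big|(\E_iG)[\Delta_iW]\big|^2\Big)^{1/2}\le M_1|G|+M_2\,\E'|\Delta G| .
\]
Lemma~\ref{lem:moments}(b) and (c) now give $\|G^*\|_s\le C\|G\|_{2s}$.

Apply \eqref{eq:induction} to each term on the right side of \eqref{eq:ibp}, and use \eqref{eq:Rj}. The tensor $G^*$ has rank $k-1$, and $R_j$ has rank $k-1+j$. So the quantity $\sigma^{1-k}\rho^{a\eps}$ is multiplied by $\sigma$ for $G^*$, by $\rho$ for $R_1$, and by $(\rho/\sigma)^{j-1}$ for $R_j$ with $j\ge2$. Each of these factors is at most $\rho^\eps$. This proves \eqref{eq:induction} for $a+1$.

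\smallskip\noindent{\it (iii) Passing to deterministic tensors.}
Define $\partial G=\sum_i\E_i[G\otimes X_i]$. Suppose that $G=G_j$ is a single Hoeffding component, with $j\ge1$. Then $jG=\sum_i(G-\E_iG)$, and $\partial G$ is a single component of order $j-1$.

Apply (i) to $B_i=G^{\{i\}}-\E_iG$. We have $\E'B_i=0$, and $\|B\|_s\le2\|\Delta G\|_s\le C\|G\|_s$. The same exchange as above shows that the left side of \eqref{eq:taylor} equals $j\mathcal L(G)$, and $R_0=\partial G$. By \eqref{eq:Rj} and \eqref{eq:regular},
\begin{equation}\label{eq:annihilate}
j\mathcal L(G_j)=\mathcal L(\partial G_j)+O(\rho\|G_j\|_s),\qquad\|\partial G_j\|_s\le C\|G_j\|_{2s}.
\end{equation}
Iterating, we get
\begin{equation}\label{eq:determ}
\mathcal L(G_j)=\frac{\mathcal L(\partial^jG_j)}{j!}+O(\rho\|G_j\|_s),\qquad
\partial^jG_j=\sum_{i_1,\dots,i_j\text{ distinct}}\E[G_j\otimes X_{i_1}\otimes\dots\otimes X_{i_j}].
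\end{equation}
If $\Theta$ is symmetric in its last $j$ indices, then orthogonality and $\sum_i\Var(X_i)=I_d$ give $\E|\sum_{\text{distinct}}\Theta[X_{i_1},\dots,X_{i_j}]|^2\le j!\,|\Theta|^2$. By duality, for any square-integrable $G$,
\begin{equation}\label{eq:bessel}
|\partial^jG_j|\le\sqrt{j!}\,\|G_j\|_2 .
\end{equation}

\smallskip\noindent{\it (iv) The Stein operator.}
The first assertion of the proposition is \eqref{eq:regular} for constant $G$. For the second, apply (i) to $B_i=X_i'$, for which $\|B\|_s\le C\sqrt d$. The left side of \eqref{eq:taylor} is $\mathcal L(W)$. We have $R_0=I_d$ and $R_1=(\partial D)^\top$, and $\|R_j\|_s\le C\sqrt d\,\rho^2$ for $j\ge3$.

In $R_2$, replacing $\Delta_iT$ by $\Delta_iW$ costs at most $C\sqrt d\,\rho^2$ in $L_s$, by \eqref{eq:opF} with $a_i=\Delta_iD$. Up to permutations of indices, what remains is
\[
\frac12\sum_i\E X_i^{\otimes3}-\sum_i\Var(X_i)\otimes X_i .
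\]
Since $|\Var(X_i)|\le\rho^2$, Lemma~\ref{lem:moments}(a) bounds the last sum by $C\sqrt d\,\rho^2$ in $L_s$. Therefore \eqref{eq:regular} gives
\[
\E\mathcal Sg(T)=\mathcal L(D)+\mathcal L(\partial D)+\frac12\,\mathcal L\Big(\sum_i\E X_i^{\otimes3}\Big)+O(\sqrt d\,\rho^2).
\]
By Lemma~\ref{lem:moments}(a) and (b), $\|D_j\|_s\le C\sqrt d\,\rho$ for $j\ge1$. So \eqref{eq:annihilate} and \eqref{eq:determ} yield
\[
\mathcal L(D)+\mathcal L(\partial D)=\sum_{j=0}^\ell\frac{j+1}{j!}\,\mathcal L(\partial^jD_j)+O(\sqrt d\,\rho^2).
\]
The terms with $j\ge3$ are $O(\omega_2)$ by \eqref{eq:regular} and \eqref{eq:bessel}. The terms with $j\le2$, together with $\frac12\mathcal L(\sum_i\E X_i^{\otimes3})$, add up to $\mathcal L(\mu_1)+\mathcal L(\mu_2)+\frac12\mathcal L(\mu_3)$. \qed

\subsection{Proof of Lemma~\ref{lem:smooth}}

Put $\eta=d^{1/4}\sigma\le1$, $L=\log(e/\sigma)$ and $u=2\sigma\sqrt L$, so that $e^{-u^2/(2\sigma^2)}\le\eta$. By Pinsker's inequality, $\dtv(Z+\sigma Z',Z)\le\sqrt d\,\sigma^2\le\eta$. Let $Y=T+\sigma Z'$ and $\tau=\dtv(Y,Z)$. It suffices to prove $d_c(T,Z)\le3\tau+C\eta L$. Fix a nonempty $A\in\mathcal A$.

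If $x\notin A$, a separating hyperplane shows that $\P(x+\sigma Z'\in A^{-u})\le\eta$. By Lemma~\ref{lem:ball},
\[
\P(T\in A)\ge\P(Y\in A^{-u})-\eta\ge\P(Z\in A)-\tau-C\eta L .
\]

For the reverse inequality, we need the noise sensitivity of a closed convex set $B$; compare \citet{KOS}. Let $N$ be an independent standard normal variable. Separation and Lemma~\ref{lem:ball} give
\[
\P(Z\notin B,\ Z+\sigma Z''\in B)\le\P(0<\dist(Z,B)\le\sigma|N|)\le C\eta .
\]
The probability of the opposite crossing differs from this one by at most $\eta$. Hence
\begin{equation}\label{eq:noise}
\P(Z\in B,\ Z+\sigma Z''\notin B)\le C\eta .
\end{equation}

Let $F=\dist(\cdot,A)$, which is convex and $1$-Lipschitz, and let $J(x)=\E F(x+\sigma Z')$. If $J(x)\le100\sigma$, Gaussian concentration gives $\P(x+\sigma Z'\notin A^{100\sigma+u})\le\eta$. Therefore
\begin{equation}\label{eq:flat}
\P(J(T)\le100\sigma)\le\P(Z\in A)+\tau+C\eta L .
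\end{equation}
Now let $x\in A$ with $J(x)>100\sigma$. Since $F(x)=0$, convexity gives $\E F(x+\sqrt2\sigma Z')\ge\sqrt2J(x)$. Given $T=x$, the Poincar\'e and Chebyshev inequalities show that, with probability at least $1/2$,
\[
|F(Y)-J(x)|\le2\sigma\quad\text{and}\quad F(Y+\sigma Z'')\ge\sqrt2J(x)-3\sigma .
\]
These inequalities imply $F(Y)\ge\sigma$ and $F(Y+\sigma Z'')>\frac43F(Y)$. Hence
\[
\P(T\in A,\ J(T)>100\sigma)\le2\tau+2\,\P\Big(F(Z)\ge\sigma,\ F(Z+\sigma Z'')>\tfrac43F(Z)\Big).
\]
On the last event, $F(Z)\le3\sigma|Z''|$. Also $\P(|Z''|>\sigma^{-3})\le d\sigma^6\le\eta$. Outside this exceptional event, the step from $Z$ to $Z+\sigma Z''$ leaves one of the convex sets $\{F\le(4/3)^j\sigma\}$ with $0\le j\le CL$. By \eqref{eq:noise}, the last probability is at most $C\eta L$. Adding \eqref{eq:flat} completes the proof. \qed

\subsection{Proofs of Lemmas~\ref{lem:moments} and~\ref{lem:reduce}}

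\begin{proof}[Proof of Lemma~\ref{lem:moments}]
For real $G$, part (a) is the moment form of the Efron--Stein inequality \citep{BBLM}. For general $G$, apply it to the inner product of $G$ with an independent standard Gaussian vector, and average. Part (d) follows from the matrix Rosenthal inequality \citep[Theorem~A.1]{CGT}, which bounds the norm in question by $1+C\sqrt{s+\log d}\,\|\max_i|X_i|\|_s$.

For (b) and (c), let $\varsigma$ be uniform on $\{\pm1\}^n$, and exchange $\xi_i$ with $\xi_i'$ whenever $\varsigma_i=-1$. This preserves the law of $(\xi,\xi')$. For fixed $(\xi,\xi')$, a statistic of order at most $q$ becomes a polynomial in $\varsigma$ of degree at most $q$, and $\Delta_i$ becomes the difference under a flip of $\varsigma_i$. Parseval's identity gives
\[
\E_\varsigma|\Delta G|^2\le4q\,\E_\varsigma|G|^2,\qquad
\E_\varsigma\Big|\sum_i\Delta_iY_i\Big|^2\le q\sum_i\E_\varsigma|\Delta_iY_i|^2 .
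\]
The second inequality holds because every monomial of $\Delta_iY_i$ contains $\varsigma_i$. By Bonami's hypercontractive inequality, the $L_s$ and $L_2$ norms of Hilbert-valued polynomials of degree at most $q$ are equivalent. Taking $s$th powers and averaging over $(\xi,\xi')$ gives the bound on $\Delta G$. It also gives (c), since $\sum_iY_i=-\E'\sum_i\Delta_iY_i$.

Finally, for $0\le t\le1$, the operator $N_t=\prod_i\{t+(1-t)\E_i\}$ is a contraction of $L_s$, and $N_tG=\sum_jt^jG_j$. Lagrange interpolation in $t$ bounds each $\|G_j\|_s$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:reduce}]
(a) Write $\rho=\rho_4$ and $\bar D=D-\E D$. By Lemma~\ref{lem:moments}(a), $\|B\bar D\|_4\le C\rho|B|$ for every matrix $B$. In particular, $\Var(D)\preceq C\rho^2I_d$. We have $\E T=\mu_1$ and
\[
|\Var(T)-I_d-\mu_2|=|\Var(D)|\le C\sqrt d\,\rho^2 .
\]
Moreover,
\[
\E(T-\E T)^{\otimes3}-\mu_3=\Sym\E\big[(3W+\bar D)\otimes\bar D^{\otimes2}\big]+3\Sym\E\Big[\bar D\otimes\sum_iX_i^{\otimes2}\Big].
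\]
For symmetric $B$, we have $|\Delta\la B\bar D,\bar D\ra|\le2\|\Delta D\|_\op|B\bar D|+\|\Delta D\|_\op^2|B|$. Hence $\Var\la B\bar D,\bar D\ra\le C\rho^4|B|^2$. By Lemma~\ref{lem:moments}(d),
\[
\Var\sum_i\la BX_i,X_i\ra\le\E\Big[\max_i|X_i|^2\sum_i|BX_i|^2\Big]\le C\rho^2|B|^2 .
\]
For centered $U$ and any $V$, $|\E[U\otimes V]|\le\|U\|_2\|\Var(V)\|_\op^{1/2}$. Since $\|W\|_2=\sqrt d$ and $\|\bar D\|_2\le C\sqrt d\,\rho$, both third-order terms have norm at most $C\sqrt d\,\rho^2$.

(b) We follow the semigroup method of \citet{Pisier}. For complex $\zeta$, let $N_\zeta$ multiply by $\zeta^j$ the $j$th Hoeffding component with respect to the independent pairs $(\xi_i,\xi_i')$. These components commute with each $\Delta_i$, so the $j$th component of $\Delta D$ is $\Delta D_j$.

Let $S_p$ be the Schatten class of $d\times n$ matrices. The operator $N_{e^{-t}}$ is a contraction of $L_\infty(S_\infty)$ for $t\ge0$, and of $L_2(S_2)$ for imaginary $t$. Apply Stein's interpolation theorem to the family $N_{\exp(-te^{\pm\mathrm i\pi z/2})}$, $0\le\operatorname{Re}z\le1$. At $z=2/p$, it shows that $N_\zeta$ is a contraction of $L_p(S_p)$ on the two spirals $\zeta=\exp(-te^{\pm\mathrm i\pi/p})$, $t\ge0$. Their arcs $0\le t\le\pi/\sin(\pi/p)$ form a closed curve around the origin. By Cauchy's formula, the projection onto the $j$th component has norm at most $C_{p,j}$ on $L_p(S_p)$. It remains to use $\|\cdot\|_\op\le\|\cdot\|_{S_p}\le d^{1/p}\|\cdot\|_\op$.
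\end{proof}

\subsection{Proof of Lemma~\ref{lem:stab}}\label{sec:stab}

Put $\eta=\|S(v-v^\circ)\|_2$, and assume $\eta>0$. We first prove a general estimate. Let $v_J$ denote the block of $x$-coordinates of level $J$ for every $J$, or else the block of $y$-coordinates of level $J$ for every $J$. Let $A_J$ be bounded matrices, with a common number of rows, that depend only on the coordinates of $v$ preceding the $J$th block. We claim that
\begin{equation}\label{eq:general}
\sum_{I\le J}4^I\,\E|A_I^\top A_J|^2\le4\quad\Longrightarrow\quad\Big\|\sum_JA_J(v_J-v_J^\circ)\Big\|_2\le5\sqrt\eta .
\end{equation}

Put $\Gamma_J=\eta4^JA_JA_J^\top$ and $R_J=(\mathrm{Id}+\sum_{I\le J}\Gamma_I)^{-1}$, with $R_{-1}=\mathrm{Id}$. The resolvent identity gives
\[
R_{J-1}-R_J=R_J\Gamma_JR_J+R_J\Gamma_JR_{J-1}\Gamma_JR_J\succeq R_J\Gamma_JR_J .
\]
Summing over $J$, we see that the block row matrix $(2^JR_JA_J)_J$ has operator norm at most $\eta^{-1/2}$. Hence $\|\sum_JR_JA_J(v_J-v_J^\circ)\|_2\le\sqrt\eta$.

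The sums $\sum_J(\mathrm{Id}-R_J)A_Jv_J$ and $\sum_J(\mathrm{Id}-R_J)A_Jv_J^\circ$ are martingale transforms, in the filtrations of $v$ and of $(v,v^\circ)$ respectively. Since $(\mathrm{Id}-R_J)^2\preceq\sum_{I\le J}\Gamma_I$, each has squared $L_2$ norm at most
\[
\sum_J\E|(\mathrm{Id}-R_J)A_J|^2\le\eta\sum_{I\le J}4^I\,\E|A_I^\top A_J|^2\le4\eta .
\]
This proves \eqref{eq:general}.

Let $\Theta^J$ be the part of $\Theta^\triangle$ whose second index has level $J$. It is the restriction of $\Theta$ to a product set of indices, with levels $\le J$, $=J$ and $\ge J$. By \eqref{eq:sv} and the symmetry of $\Theta$,
\begin{equation}\label{eq:flatten}
|\Theta^J(\cdot,a,\cdot)|\le2^{-J}|a|,\qquad|\Theta^J(\cdot,\cdot,a)|\le2^{-J}|a|\qquad\text{for all }a .
\end{equation}
Write $v=(v',v'')$ and $v^\circ=(v^{\circ\prime},v^{\circ\prime\prime})$. Let $K_J(v')$ be the matrix of the map $a\mapsto\Theta^J(v',a,\cdot)$ on the coordinates of level $J$. Then
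\begin{equation}\label{eq:split}
Q(v)-Q(v^\circ)=\sum_JK_J(v')(v_J''-v_J^{\circ\prime\prime})+\sum_JK_J(v'-v^{\circ\prime})\,v_J^{\circ\prime\prime}.
\end{equation}

For the first sum, write $K_I(v')^\top K_J(v')=\sum_{i,j}v_i'v_j'C_{ij}$, where $C_{ij}=K_I(\mathbf e_i)^\top K_J(\mathbf e_j)$ and $(\mathbf e_i)$ is the chosen basis. The $v_i'$ are i.i.d., symmetric and bounded by one, so
\[
\E|K_I(v')^\top K_J(v')|^2\le\Big|\sum_iC_{ii}\Big|^2+2\sum_{i,j}|C_{ij}|^2\le3\cdot4^{-J}|\Theta^I|^2 .
\]
Here the two terms are bounded by the two inequalities in \eqref{eq:flatten}, respectively. Since $\sum_I|\Theta^I|^2\le1$, \eqref{eq:general} bounds the first sum in \eqref{eq:split} by $5\sqrt\eta$ in $L_2$.

The second sum is a martingale transform. Its $L_2$ norm is at most
\[
\|\Theta^\triangle(v'-v^{\circ\prime},\cdot,\cdot)\|_2=\Big\|\sum_JA_J(v_J'-v_J^{\circ\prime})\Big\|_2,
\]
where now $A_J$ is the deterministic map $a\mapsto\Theta^\triangle(a,\cdot,\cdot)$ on the coordinates of level $J$. For such $a$, the matrix $\Theta^\triangle(a,\cdot,\cdot)$ is obtained from $\Theta(a,\cdot,\cdot)$ by setting some entries to zero. Thus $\|A_J\|_\op\le2^{-J}$ by \eqref{eq:sv}, and
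\[
\sum_{I\le J}4^I|A_I^\top A_J|^2\le\frac43\sum_I|A_I|^2\le\frac43 .
\]
A second application of \eqref{eq:general} completes the proof. \qed

\end{document}
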